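\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[left=3cm,right=3cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\title[Gradient continuity for $\delta$-monotone equations]{H\"older continuity of the gradient for $\delta$-monotone elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

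\begin{document}

\begin{abstract}
We show that, in every dimension $N\ge2$, finite energy solutions of
\[
\Div\A(Du)=0
\]
are locally $C^{1,\alpha}$ whenever $\A$ is a non-constant $\delta$-monotone field, with $\alpha$ depending only on $N$ and $\delta$. This covers the local minimisers of all quasiuniformly convex functionals, which Marino and Mosconi proved to be Lipschitz, and needs no variational structure. For equations with a right-hand side we obtain a pointwise bound on $\A(Du)$ by the Riesz potential of the datum. In particular, $Du$ is continuous when the datum belongs to the Lorentz space $L^{N,1}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview and main results}
Let $\Omega\subseteq\R^N$ be open, $N\ge2$. We study the interior regularity of solutions of
\beq\label{eq}
\Div\A(Du)=0\qquad\text{in }\Omega,
\eeq
where $\A:\R^N\to\R^N$ is continuous, non-constant and \emph{$\delta$-monotone} for some $\delta\in\,]0,1]$, that is,
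\beq\label{mon}
(\A(w)-\A(z))\cdot(w-z)\ge\delta\,|\A(w)-\A(z)|\,|w-z|\qquad\forall\,z,w\in\R^N.
\eeq
These assumptions are in force throughout. By a \emph{finite energy solution} we mean a distributional solution $u\in W^{1,1}_{\rm loc}(\Omega)$ such that $(\A(Du)-\A(0))\cdot Du\in L^1_{\rm loc}(\Omega)$.

The main examples are the gradients of the \emph{$H$-quasiuniformly convex} ($H$-q.\,u.\,c.) integrands of Kovalev and Maldonado \cite{KoMa}. These are the convex, non-affine $F\in C^1(\R^N)\cap W^{2,1}_{\rm loc}(\R^N)$ such that
\beq\label{quc}
\lambda_{\rm max}(D^2F(z))\le H\,\lambda_{\rm min}(D^2F(z))\qquad\text{for a.\,e.\ }z\in\R^N.
\eeq
Only the ratio of the eigenvalues is controlled, and the sets where they vanish or blow up may be dense.

In the plane, finite energy solutions of \eqref{eq} are $C^{1,\alpha}$, as shown by Astala, Iwaniec and Martin \cite[Theorem 16.4.5]{AIM} through Beltrami equations. In higher dimension, Marino and Mosconi \cite{MM} proved that local minimisers of $\int F(Du)\,dx$ are locally Lipschitz for every q.\,u.\,c.\ $F$. To our knowledge, for $N\ge3$ the continuity of the gradient of these minimisers was open, and so was its boundedness for a general field obeying \eqref{mon}. Our first result settles both questions.

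\begin{theorem}\label{T1}
There exists $\alpha=\alpha(N,\delta)\in\,]0,1[$ such that every finite energy solution $u$ of \eqref{eq} belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$. Moreover, if $B_R\Subset\Omega$, then
\begin{align}
\sup_{B_{R/2}}|Du-z|&\le C_s\left(\fint_{B_R}|Du-z|^s\,dx\right)^{1/s}&&\forall\,z\in\R^N,\ s\in\,]0,1],\label{lip}\\
\osc_{B_r}Du&\le C\left(\frac rR\right)^\alpha\osc_{B_R}Du&&\forall\,r\in\,]0,R],\label{hol}
\end{align}
with $C=C(N,\delta)$ and $C_s=C_s(N,\delta,s)$.
\end{theorem}

If $F$ is $H$-q.\,u.\,c., then $DF$ is $2\sqrt H/(H+1)$-monotone and local minimisers are finite energy solutions of the Euler--Lagrange equation \cite[Sections 2 and 3]{MM}. Hence we have the following.

\begin{corollary}\label{cor}
If $F$ is $H$-q.\,u.\,c., every local minimiser of $\int_\Omega F(Du)\,dx$ belongs to $C^{1,\alpha}_{\rm loc}(\Omega)$, with $\alpha=\alpha(N,H)$, and obeys \eqref{lip} and \eqref{hol}.
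\end{corollary}

The second result allows a right-hand side. For a signed Radon measure $\mu$, let
\[
{\bf I}^\mu(x,R)=\int_0^R\frac{|\mu|(B_r(x))}{r^{N-1}}\,\frac{dr}{r}.
\]

\begin{theorem}\label{T2}
Let $u$ be a finite energy solution of $\Div\A(Du)=\mu$ in $\Omega$, and set $V=\A(Du)$. If $B_R(x)\Subset\Omega$ and ${\bf I}^\mu(x,R)<\infty$, then $x$ is a Lebesgue point of $V$ and
\beq\label{pot}
|V(x)-\xi|\le C\fint_{B_R(x)}|V-\xi|\,dy+C\,{\bf I}^\mu(x,R)\qquad\forall\,\xi\in\R^N,
\eeq
with $C=C(N,\delta)$. If $\mu\in L^{N,1}_{\rm loc}(\Omega)$, then $u\in C^1(\Omega)$. If $\mu\in L^q_{\rm loc}(\Omega)$ for some $q>N$, then $u\in C^{1,\beta}_{\rm loc}(\Omega)$ with $\beta=\beta(N,\delta,q)>0$.
\end{theorem}

\begin{remark}[Comments on the statements]\
\begin{itemize}
\item If $F\ge F(0)=0$ is q.\,u.\,c., then $F(z)$ is comparable to a doubling Young function of $|z|$ \cite[Section 3]{MM}. So \eqref{lip} and Jensen's inequality give back the estimate $\sup_{B_R}F(Du)\le C\fint_{B_{2R}}F(Du)\,dx$ of \cite[Theorem 1.1]{MM}. That theorem is not used in our proof.
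\item The remark following \cite[Theorem 1.1]{MM} suggests that $Du$ should be bounded for data in $L^q$, $q>N$. Theorem \ref{T2} confirms this. The condition $\mu\in L^{N,1}$ is optimal in the Lorentz scale already for the Laplacian \cite{Ci}.
\item Among smooth integrands with $D^2F>0$, condition \eqref{quc} is \emph{necessary} for \eqref{lip}. Indeed, assume \eqref{lip} with $s=1$. By the implicit function theorem, each polynomial $w$ with ${\rm Tr}(D^2F(z)D^2w)=0$ gives solutions $z\cdot x+t\,w+o(t)$ in $C^2(\overline{B_2})$, whence $\sup_{B_{1/2}}|Dw|\le C\fint_{B_1}|Dw|\,dx$. In coordinates diagonalising $D^2F(z)$ we can take $w={\rm Re}\,P(x_1+i\sqrt{\lambda_{\rm min}/\lambda_{\rm max}}\,x_N)$, for any real polynomial $P$. If $\lambda_{\rm max}/\lambda_{\rm min}$ were unbounded, the inequality would hold for every $w=P(x_1)$, which is false.
\item The proof does not identify the best exponent $\alpha$.
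\end{itemize}
\end{remark}

\subsection{The r\^ole of the degeneracy set}
Each derivative $\partial_eu$ formally solves
\[
\Div\big(D\A(Du)\,D\partial_eu\big)=0.
\]
The coefficient matrix is a uniformly elliptic one multiplied by the scalar weight $|D\A(Du)|$. For the $p$-Laplacian the weight is a function of $|Du|$, and the classical proofs distinguish two cases: either $Du$ stays away from the origin and the weight is harmless, or $\sup|Du|$ decreases in a smaller ball. Under \eqref{mon} there may be no open set of gradients on which the weight is harmless, and this alternative is not available.

We therefore never differentiate the equation. We compare $u$ with an envelope of its own translates, chosen so that the weight becomes constant along segments.

\subsection{Outline of the proof}
Let $K$ be the convex hull of $Du(B_1)$. We show that the convex hull of $Du(B_{1/4})$ has a smaller mean width, by a fixed factor. There are three ingredients.

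The first is a \emph{rising sun estimate}. Suppose that all difference quotients of $u$ in a direction $e$, with a given step, are at least $L$. Then
\[
v(x)=\min_t\{u(x+te)-Lt\}
\]
is a supersolution, the set $\{v<u\}$ meets lines parallel to $e$ in short intervals, and $Dv$ is constant on each of them. A one-dimensional Poincar\'e inequality is thus available whatever the weight, and it forces $u-v$ to be exponentially small. Halving the step repeatedly gives a bound on $\partial_eu$. This already proves \eqref{lip}. It also shows that a cap of $K$ is missed by $Du(B_{1/4})$ unless the slope of $u$ is almost extremal along a whole segment.

The second ingredient is a lower bound, in the presence of such a segment, for the measure of the set where $Du$ lies in the cap. The segment alone gives roughly the volume of the polar body of the cap. The equation improves this by a power of the ratio between the diameter and the height of the cap.

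The third is a lemma of convex geometry: for any measure on $K$, some cap has measure at most a constant times the volume of its polar body. For this cap, the previous step forces diameter and height to be comparable. Then $u$ is almost monotone in a cone of directions, and the Harnack inequality shows that $Du$ is almost constant.

\subsection{Related results}
When the eigenvalues of $D\A(z)$ are controlled by a function of $|z|$, $C^{1,\alpha}$ regularity is classical; see Lieberman \cite{L} and the recent account by Antonini \cite{An}. Guarnotta and Mosconi \cite{GM} proved that $DF(Du)\in W^{1,2}_{\rm loc}$ for q.\,u.\,c.\ $F$. Their Cordes-type theorem gives $DF(Du)\in W^{1,m}_{\rm loc}$ if $H\le H_0(N,m)$, and hence Corollary \ref{cor} for $H$ close to $1$.

For merely strictly monotone fields in the plane we refer to \cite{DS,LT}. In higher dimension, Mooney \cite{Mo} proved that Lipschitz minimisers are $C^1$ when $D^2F$ degenerates at finitely many points of a $2$-plane. He also found a strictly convex integrand in $\R^4$ with a Lipschitz minimiser which is not $C^1$.

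Gradient bounds by Riesz potentials for equations of $p$-Laplacian type are due to Kuusi and Mingione \cite{KM} for $p\ge2$; see \cite{Ba} for Orlicz growth and \cite{DZ,NP} for the singular range. Our deduction of Theorem \ref{T2} from Theorem \ref{T1} follows the comparison scheme of those works, with truncation estimates in the manner of \cite{BB}.

Several other ideas used below have a history. Comparison with translates underlies the Hilbert--Haar method, and letting the increment vary recalls the method of Ishii and Lions \cite{IL}. The envelope $v$ is the one of F.~Riesz's rising sun lemma. Cutting caps off the gradient image is a standard form of De Giorgi's argument (see \cite{Mo}), and Lemma \ref{caps} is in the spirit of the cap coverings of \cite{BL}.

\subsection{Structure of the paper}
Section \ref{S2} recalls the properties of $\delta$-monotone fields, Section \ref{S3} contains a Caccioppoli inequality, and Section \ref{S4} reduces Theorem \ref{T1} to a priori estimates. The three ingredients above occupy Sections \ref{S5}, \ref{S6} and \ref{S7}. The main results are proved in Section \ref{S8}.

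\medskip
{\bf Notations.} Balls denoted by $B_r$ within one statement are concentric. The measure of $E$ is $|E|$, and $\osc_EDu=\diam Du(E)$. The letters $c,C$ denote positive constants depending only on $N$ and $\delta$, unless a subscript indicates otherwise.

\section{$\delta$-monotone fields}\label{S2}

By Kovalev's theorem \cite{K} (see also \cite[Section 2]{MM}), $\A$ is a quasisymmetric homeomorphism of $\R^N$. More precisely, there is $\kappa=\kappa(N,\delta)\ge1$ such that
\beq\label{qs}
\frac{|\A(w)-\A(z)|}{|\A(w')-\A(z)|}\le C\max\{\theta^\kappa,\theta^{1/\kappa}\},\qquad\theta=\frac{|w-z|}{|w'-z|},
\eeq
whenever $w'\ne z$. For $z\in\R^N$ and $t\ge0$ set
\[
a_z(t)=\max_{|w-z|\le t}|\A(w)-\A(z)|,\qquad\Phi_z(t)=t\,a_z(t).
\]

\begin{lemma}
For all $z,w\in\R^N$,
\beq\label{A1}
|\A(w)-\A(z)|\le a_z(|w-z|),\qquad(\A(w)-\A(z))\cdot(w-z)\ge c\,\Phi_z(|w-z|).
\eeq
If $|w-z|\le\rho$ and $0<t\le\rho$, then
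\beq\label{A2}
c\,(t/\rho)^\kappa\,a_z(\rho)\le a_w(t)\le C\,(t/\rho)^{1/\kappa}\,a_z(\rho).
\eeq
\end{lemma}

\begin{proof}
By \eqref{qs}, $a_z(|w-z|)\le C|\A(w)-\A(z)|$. This gives \eqref{A1} through \eqref{mon} and, using \eqref{qs} again, \eqref{A2} for $w=z$. The general case follows from $a_w(\rho)\le2a_z(2\rho)\le Ca_z(\rho)$ and from the same inequality with $z$ and $w$ exchanged.
\end{proof}

We will often use the invariances of the problem. If $u$ solves \eqref{eq}, so does $u(x_0+rx)/r$. Moreover, for $\rho\sigma>0$ the function $(u-z\cdot x)/\rho$ solves the equation associated with
\beq\label{inv}
\zeta\mapsto\frac{\A(z+\rho\,\zeta)-\A(z)}{\sigma},
\eeq
which is $\delta$-monotone with the same $\delta$.

Write $\Phi=\Phi_0$. By \eqref{A1}, $u$ has finite energy if and only if $\Phi(|Du|)\in L^1_{\rm loc}$. By \eqref{A2}, $\Phi$ is comparable to the Young function $\int_0^ta_0$, which satisfies the $\Delta_2$ condition together with its conjugate, and
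\beq\label{young}
s\,a_0(t)\le\eps\,\Phi(t)+C_\eps\,\Phi(s)\qquad\forall\,s,t\ge0,\ \eps>0.
\eeq
As in \cite[Section 3]{MM}, the Orlicz--Sobolev space $W^{1,\Phi}(B)$ on a ball is then reflexive, mollifications converge, and \eqref{eq} can be tested with functions in $W^{1,\Phi}_0(B)$, $B\Subset\Omega$. In the setting of Theorem \ref{T2}, mollification gives
\beq\label{test}
\left|\int V\cdot D\varphi\,dx\right|\le\|\varphi\|_\infty\,|\mu|(B)
\eeq
for all bounded $\varphi\in W^{1,\Phi}(B)$ with compact support in $B$.

\begin{definition}
We call $u$ a \emph{regular solution} if it is a smooth solution of \eqref{eq} for a smooth $\delta$-monotone field $\A$ such that $D\A(z)\zeta\cdot\zeta>0$ for all $z$ and all $\zeta\ne0$.
\end{definition}

For such a field, letting $w\to z$ in \eqref{A1} gives $D\A(z)\zeta\cdot\zeta\ge c\,\|D\A(z)\|\,|\zeta|^2$. Dividing ${\rm Tr}(D\A(Du)D^2u)=0$ by $\|D\A(Du)\|$, we get a uniformly elliptic equation in non-divergence form. The Krylov--Safonov theorem \cite[Corollary 9.25]{GT} therefore yields
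\beq\label{harnack}
\sup_{B_{r/2}(x)}u\le C\,u(x)\qquad\text{for every regular solution $u\ge0$ in }B_r(x).
\eeq

\section{Caccioppoli inequality}\label{S3}

A Lipschitz function $v$ is a \emph{supersolution} if $\int\A(Dv)\cdot D\varphi\,dx\ge0$ for all Lipschitz $\varphi\ge0$ with compact support.

\begin{lemma}[Caccioppoli inequality]\label{cac}
Let $u$ be a Lipschitz solution and $v$ a Lipschitz supersolution in $B_{r+d}$. Set $g=(u-v)_+$ and $Z=Dv$. Then
\[
\int_{B_r}\Phi_Z(|Dg|)\,dx\le C\int_{B_{r+d}\setminus B_r}\Phi_Z(g/d)\,dx.
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the radial cut-off equal to $1$ on $B_r$ and decreasing linearly to $0$ on $\partial B_{r+d}$. Testing with $\eta^{\kappa+1}g$ and using \eqref{A1},
\[
\int\eta^{\kappa+1}\,\Phi_Z(|Dg|)\,dx\le C\int_{B_{r+d}\setminus B_r}\eta^\kappa\,\frac gd\,a_Z(|Dg|)\,dx.
\]
Where $g/d\le\eps\eta|Dg|$, the last integrand is at most $\eps\,\eta^{\kappa+1}\Phi_Z(|Dg|)$, and is absorbed for small $\eps$. Elsewhere \eqref{A2} gives $a_Z(|Dg|)\le C(\eps\eta)^{-\kappa}a_Z(g/d)$, and the claim follows.
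\end{proof}

The left-hand side will be estimated from below one line at a time.

\begin{lemma}\label{line}
Let $I$ be a segment of length at most $\ell$, along which a Lipschitz function $g$ has total variation at least $2m$. If $g$ is differentiable at a.\,e.\ point of $I$ and $Z:I\to\R^N$ is measurable, then
\[
\int_I\Phi_Z(|Dg|)\,d\mathcal H^1\ge m\,\inf_Ia_Z(m/\ell).
\]
\end{lemma}

\begin{proof}
The part of $I$ where $|Dg|<m/\ell$ contributes at most $m$ to $\int_I|Dg|$. The rest thus contributes at least $m$, and there $a_Z(|Dg|)\ge a_Z(m/\ell)$.
\end{proof}

\begin{lemma}\label{env}
If $u$ is a regular solution and $L\in\R$, then $v(x)=\min_{0\le t\le\tau}\{u(x+te)-Lt\}$ is a supersolution in the open set where it is defined.
\end{lemma}

\begin{proof}
Let $v_1,v_2$ be Lipschitz supersolutions and $\chi=\min\{1,(v_2-v_1)_+/\eps\}$. Test $v_1$ with $\varphi\chi$ and $v_2$ with $\varphi(1-\chi)$. By monotonicity,
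\[
\int\big(\chi\,\A(Dv_1)+(1-\chi)\,\A(Dv_2)\big)\cdot D\varphi\,dx\ge\int\varphi\,\big(\A(Dv_2)-\A(Dv_1)\big)\cdot D\chi\,dx\ge0.
\]
Letting $\eps\downarrow0$ shows that $\min\{v_1,v_2\}$ is a supersolution. Now $v$ is the locally uniform limit of minima over finitely many values of $t$. These are locally equi-Lipschitz and uniformly semiconcave, so their gradients converge a.\,e.\ to $Dv$, and we can pass to the limit.
\end{proof}

\section{A regularising procedure}\label{S4}

\begin{lemma}\label{reg}
Assume that \eqref{lip} and \eqref{hol} hold for regular solutions. Let $B$ be a ball and let $\psi$ have finite energy in a neighbourhood of $\overline B$. Then there is a solution $v\in\psi+W^{1,\Phi}_0(B)$ of \eqref{eq} which is $C^{1,\alpha}_{\rm loc}(B)$ and obeys \eqref{lip} and \eqref{hol} on every ball compactly contained in $B$. If $\psi$ solves \eqref{eq}, then $v=\psi$.
\end{lemma}

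\begin{proof}
Let $\varphi_\eps$ be standard mollifiers and $\A_\eps=\A*\varphi_\eps+\eps\,{\rm Id}$. For fixed $w-z$, condition \eqref{mon} asks that $\A(w)-\A(z)$ lie in a closed convex cone containing $w-z$. Hence $\A_\eps$ is $\delta$-monotone, and its Jacobian is positive definite.

The smooth functions $\psi_n=\psi*\varphi_{1/n}$ converge to $\psi$ in $W^{1,\Phi}(B)$ and satisfy the bounded slope condition on $\partial B$. By \cite[Section 11.3]{GT}, the Dirichlet problem for $\A_\eps$ with datum $\psi_n$ has a classical, hence regular, solution whose gradient is bounded independently of $\eps$. By the assumed estimates, along a sequence $\eps\downarrow0$ these solutions converge uniformly and in $C^1_{\rm loc}(B)$ to a Lipschitz solution $v_n$ of \eqref{eq}. It equals $\psi_n$ on $\partial B$ and obeys \eqref{lip} and \eqref{hol}.

Testing with $v_n-\psi_n$ and using \eqref{A1} and \eqref{young} gives $\int_B\Phi(|Dv_n|)\,dx\le C\int_B\Phi(|D\psi_n|)\,dx$. A subsequence of $(v_n)$ therefore converges weakly in $W^{1,\Phi}(B)$ and in $C^1_{\rm loc}(B)$, and its limit $v$ has the stated properties. If $\psi$ is a solution, testing both equations with $v-\psi$ gives $v=\psi$ by \eqref{A1}.
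\end{proof}

\section{A rising sun estimate}\label{S5}

\begin{definition}
Let $|e|=1$ and $\omega\in\,]0,1]$. A regular solution $u$ in $B_1$ is \emph{$(e,\omega)$-monotone} if
\beq\label{P}
\partial_eu\ge0\qquad\text{and}\qquad\omega\,|Du|\le1+\partial_eu\qquad\text{in }B_1.
\eeq
\end{definition}

In this case $Du\cdot(e+y)\ge-1$ for $|y|\le\omega$. So, as long as both points lie in $B_1$,
\beq\label{cone}
u(x+t(e+y))\ge u(x)-t\qquad\forall\,t\ge0,\ |y|\le\omega.
\eeq

\begin{lemma}\label{sun}
Let $u$ be $(e,\omega)$-monotone, $L\in[1/2,1]$, $\gamma\in\,]0,1[$, $0<\tau\le1/16$ and $r\le1/2$. Assume that
\beq\label{hyp}
u(x+\tau e)-u(x)\ge L\tau\qquad\forall\,x\in B_r.
\eeq
Then, with $d=C_0\,\tau\log\frac{2}{\omega\gamma\tau}$ and a suitable $C_0=C_0(N,\delta)$,
\[
u(x+te)-u(x)\ge Lt-\gamma\tau\qquad\forall\,x\in B_{r-d},\ t\in[0,\tau].
\]
\end{lemma}

\begin{proof}
Let $v$ be the supersolution of Lemma \ref{env}, and set
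\[
g=u-v,\qquad Z=Dv,\qquad U=\{x\in B_r:g(x)>0\},\qquad\rho=2/\omega.
\]
Since $\partial_eu\ge0$, we have $0\le g\le\tau$. We must prove that $g\le\gamma\tau$ in $B_{r-d}$.

\smallskip
\emph{Step 1: the structure of $U$.} Let $w(x)=u(x)-L\,x\cdot e$, and let $\underline w(x)=v(x)-L\,x\cdot e$, which is the minimum of $w$ on the segment $[x,x+\tau e]$. If $x\in U$, then by \eqref{hyp}
\[
w(x+\tau e)\ge w(x)>\underline w(x).
\]
Thus the minimum is attained only at interior points of the segment, and it does not change when the segment slides slightly along its line. Call \emph{fibre} a connected component of the intersection of $U$ with a line parallel to $e$. We have shown that $\underline w$ is constant on each fibre. This has three consequences.
\begin{itemize}
\item[(a)] Since $U$ is open, if $v$ is differentiable at one point of a fibre, then it is differentiable at all of them, and $Z$ is constant on the fibre.
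\item[(b)] $|Z|\le\rho$ a.\,e.\ in $U$. Indeed, let $v$ be differentiable at $x\in U$, and let $y=x+te$ be a minimum point. Then $u(\cdot+te)-Lt$ touches $v$ from above at $x$, so $Z(x)=Du(y)$. Moreover $\partial_eu(y)=L\le1$, and \eqref{P} applies.
\item[(c)] Fibres have length at most $\tau$. Indeed, if $[x,x+\tau e]\subset U$ and $y$ minimises $w$ on this segment, then $w(y)=\underline w(x)=\underline w(y)$. This means $g(y)=0$, a contradiction.
\end{itemize}

\smallskip
\emph{Step 2: exponential decay.} Set
\[
\mathcal E(s)=\int_{B_s}\Phi_Z(g/\tau)\,dx,
\]
and let $s\le r-2\tau$. By (c), a fibre $I$ meeting $B_s$ has closure in $B_{s+\tau}$, so $g$ vanishes at both its endpoints. Let $m=\max_Ig$. For the fibres on a.\,e.\ line, (a) and Lemma \ref{line} give
\[
\int_I\Phi_Z(|Dg|)\,d\mathcal H^1\ge m\,a_Z(m/\tau)=\tau\,\Phi_Z(m/\tau)\ge\int_I\Phi_Z(g/\tau)\,d\mathcal H^1.
\]
By Fubini's theorem and Lemma \ref{cac},
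\[
\mathcal E(s)\le\int_{B_{s+\tau}}\Phi_Z(|Dg|)\,dx\le C\,\big(\mathcal E(s+2\tau)-\mathcal E(s)\big).
\]
Hence $\mathcal E(s)\le\vartheta\,\mathcal E(s+2\tau)$ with $\vartheta=\vartheta(N,\delta)<1$. Also, $\mathcal E(r)\le C\,a_0(\rho)$ by (b), \eqref{A2} and $g\le\tau$. Iterating,
\beq\label{decay}
\mathcal E(r-d+\tau)\le C\,\vartheta^{d/(2\tau)}\,a_0(\rho).
\eeq

\smallskip
\emph{Step 3: conclusion.} Suppose that $g(x_0)>\gamma\tau$ for some $x_0\in B_{r-d}$. Choose $t\in[0,\tau]$ such that $g(x_0)=u(x_0)-u(x_0+te)+Lt$. Then $t>\gamma\tau$, because $\partial_eu\ge0$. Let $\sigma=\gamma\tau/8$ and $x=x_0+\sigma(e+y)$, with $|y|\le\omega$. Since $x+(t-2\sigma)e=x_0+te-\sigma(e-y)$, two applications of \eqref{cone} give
\[
g(x)\ge u(x)-u(x+(t-2\sigma)e)+L(t-2\sigma)\ge g(x_0)-4\sigma\ge\gamma\tau/2.
\]
These points $x$ fill a ball of radius $\omega\sigma$ contained in $B_{r-d+\tau}$. By (b) and \eqref{A2},
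\[
\mathcal E(r-d+\tau)\ge c\,(\omega\gamma\tau)^N\,\gamma\,(\omega\gamma)^\kappa\,a_0(\rho).
\]
This contradicts \eqref{decay} if $C_0$ is large enough.
\end{proof}

\begin{proposition}\label{PA}
There is $c_0=c_0(N,\delta)>0$ such that
\[
T_\omega:=\frac{c_0}{\log(2/\omega)}\le\frac1{16}
\]
has the following property. If $u$ is $(e,\omega)$-monotone and $u(x+T_\omega e)-u(x)\ge T_\omega$ for all $x\in B_{1/2}$, then $\partial_eu\ge1/2$ in $B_{1/4}$.
\end{proposition}

\begin{proof}
For $j\ge0$ set
\[
\tau_j=2^{-j}T_\omega,\qquad\gamma_j=2^{-j-3},\qquad L_j=\tfrac12+2^{-j-1},\qquad d_j=C_0\,\tau_j\log\frac2{\omega\gamma_j\tau_j}.
\]
Then $\sum_jd_j\le C\,T_\omega\log\frac2{\omega T_\omega}\le1/4$ if $c_0$ is small. Let $r_0=1/2$ and $r_{j+1}=r_j-d_j$. Since $L_{j+1}=L_j-2\gamma_j$, Lemma \ref{sun} with $t=\tau_j/2$ shows by induction that
\[
u(x+\tau_je)-u(x)\ge L_j\tau_j\qquad\forall\,x\in B_{r_j}.
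\]
Divide by $\tau_j$ and let $j\to\infty$.
\end{proof}

\begin{corollary}\label{Lip}
If $u$ is a regular solution in a neighbourhood of $\overline{B_R}$, then \eqref{lip} holds, and
\beq\label{liposc}
\sup_{B_{R/2}}|Du|\le\frac CR\,\osc_{B_R}u.
\eeq
\end{corollary}

\begin{proof}
We can assume that $B_R=B_1(0)$, $z=0$ and $Du\not\equiv0$. Given $k\ge1$, let $x_0$ maximise $(1-|x|)^k|Du(x)|$ in $B_1$. Set $r=\eps(1-|x_0|)$, where $\eps=\eps(k)>0$ is such that $(1-\eps)^{-k}<4/3$. Then
\[
M:=\sup_{B_r(x_0)}|Du|<\tfrac43\,|Du(x_0)|.
\]
With $e=-Du(x_0)/|Du(x_0)|$, the function
\[
\tilde u(x)=\frac{2\,u(x_0+rx)}{Mr}+2\,e\cdot x
\]
is $(e,1/4)$-monotone, and $\partial_e\tilde u(0)<1/2$. By Proposition \ref{PA} there is $x\in B_{1/2}$ such that $\tilde u(x+Te)-\tilde u(x)<T$, where $T=T_{1/4}$. Therefore
\[
\osc_{B_r(x_0)}u\ge\frac T2\,Mr.
\]
For $k=1$ this gives \eqref{liposc}. On the other hand, by Morrey's inequality,
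\[
\osc_{B_r(x_0)}u\le Cr\left(\fint_{B_r(x_0)}|Du|^{2N}dx\right)^{\frac1{2N}}\le Cr\,M^{1-\frac s{2N}}\left(\fint_{B_r(x_0)}|Du|^s\,dx\right)^{\frac1{2N}}.
\]
Hence $r^{N/s}M\le C_s\big(\int_{B_1}|Du|^s\,dx\big)^{1/s}$, and the choice $k=N/s$ gives \eqref{lip}.
\end{proof}

\section{Segments of small slope}\label{S6}

We now examine what happens when the assumption of Proposition \ref{PA} fails. In this section $u$ is $(e,\omega)$-monotone, and
\[
f_\tau(x)=\frac{u(x+\tau e)-u(x)}{\tau}\ge0,\qquad x\in B_{7/8},\quad0<\tau\le1/16.
\]

\begin{lemma}\label{ends}
For all $x\in B_{7/8}$,
\beq\label{end}
|Du(x)|+|Du(x+\tau e)|\le\frac C\omega\,(1+f_\tau(x)).
\eeq
Moreover, if $f_\tau\le1$ at some point of $B_{1/2}$, then
\beq\label{chain}
\sup_{B_{1/2}}|Du|\le\frac C\omega\,\exp\Big(\frac C{\omega\tau}\Big).
\eeq
\end{lemma}

\begin{proof}
By \eqref{cone}, the function $u-u(x)+\tau$ is non-negative in $B_{\omega\tau}(x+\tau e)$, and at the centre it equals $\tau(1+f_\tau(x))$. So \eqref{harnack} and \eqref{liposc} bound $|Du(x+\tau e)|$ as claimed. For $|Du(x)|$, argue in the same way with $u(x+\tau e)+\tau-u$ in $B_{\omega\tau}(x)$. Finally, \eqref{end} gives $|D\log(1+f_\tau)|\le C/(\omega\tau)$. Integrating this and using \eqref{end} again yields \eqref{chain}.
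\end{proof}

Estimate \eqref{chain} is useful only if $\omega$ is bounded away from zero. For small $\omega$ we use the following.

\begin{proposition}\label{PB}
Let $S\subseteq\overline{B_1}$ be a symmetric convex body contained in a slab $\{|y\cdot\zeta|\le\omega\}$, where $|\zeta|=1$. Assume that
\beq\label{PS}
|Du\cdot y|\le1+\partial_eu\quad\text{in }B_1,\qquad\forall\,y\in S.
\eeq
If $T\le1/16$ and $f_T(x_0)\le1$ for some $x_0\in B_{1/2}$, then
\[
\big|\{x\in B_1:\partial_eu(x)\le14\}\big|\ge c\,\omega^{-\frac1{\kappa+1}}\,T^N\,|S|.
\]
\end{proposition}

\begin{proof}
Set $\tau=T/3$ and
\[
Q=x_0+\tau e+\tau S\subset B_{5/8},\qquad E=\{x\in B_{7/8}:f_\tau(x)<7\},\qquad\Lambda=|E|/|Q|.
\]
By \eqref{PS}, inequality \eqref{cone} holds for all $y\in S$. Thus $u(x)\ge u(x_0)-\tau$ and $u(x+\tau e)\le u(x_0+Te)+\tau$ for $x\in Q$. It follows that $f_\tau\le5$ in $Q$, and in particular $\Lambda\ge1$. We claim that
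\beq\label{claim}
\Lambda\ge c\,\omega^{-\frac1{\kappa+1}}.
\eeq
Let $\ell=4\Lambda\omega\tau$. If $\ell\ge1/8$ the claim is clear, so we assume $\ell<1/8$.

Apply Lemma \ref{cac} to the solutions $u+7\tau$ and $u(\cdot+\tau e)$, for which
\[
g=\tau\,(7-f_\tau)_+,\qquad Z=Du(\cdot+\tau e).
\]
By \eqref{end}, $|Z|\le\rho:=C_1/\omega$ in $E$, for some $C_1=C_1(N,\delta)\ge2$. Since $8g\le56\tau\le\rho$, we obtain from \eqref{A2}
\beq\label{up}
\int_{B_{3/4}}\Phi_Z(|Dg|)\,dx\le C\int_E\Phi_Z(8g)\,dx\le C\,\tau\,a_0(\rho)\,\Lambda\,|Q|.
\eeq

Now consider the lines parallel to $\zeta$, measured by $\mathcal H^{N-1}$ on $\zeta^\perp$. Since $Q$ lies in a slab of width $2\omega\tau$, the lines meeting $Q$ have measure at least $|Q|/(2\omega\tau)$. Those meeting $E$ in a set of length greater than $\ell$ have measure at most $|E|/\ell=|Q|/(4\omega\tau)$. So a family of lines of measure at least $|Q|/(4\omega\tau)$ meets $Q$, and meets $E$ in length at most $\ell$.

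Each of these lines contains a segment $I\subset E\cap B_{3/4}$, of length at most $\ell$, along which $g$ drops from at least $2\tau$ to $0$. As $\tau/\ell=1/(4\Lambda\omega)\le\rho$, Lemma \ref{line} and \eqref{A2} give, for a.\,e.\ such line,
\[
\int_I\Phi_Z(|Dg|)\,d\mathcal H^1\ge c\,\tau\,\Lambda^{-\kappa}\,a_0(\rho).
\]
Integrating over the lines and comparing with \eqref{up}, we find $\Lambda^{\kappa+1}\ge c/(\omega\tau)$. This proves \eqref{claim}.

Finally, if $x\in E$, the non-negative function $t\mapsto\partial_eu(x+te)$ has mean less than $7$ on $[0,\tau]$. It is therefore at most $14$ on at least half of this interval. By Fubini's theorem,
\[
\big|\{x\in B_1:\partial_eu\le14\}\big|\ge\tfrac12\,|E|=\tfrac12\,\Lambda\,\tau^N|S|,
\]
and \eqref{claim} concludes the proof.
\end{proof}

\section{Caps of a convex set}\label{S7}

Let $K\subseteq\overline{B_1(0)}$ be non-empty, compact and convex, with support function $h_K(y)=\max_{z\in K}z\cdot y$. For $|e|=1$ and $q>0$, define the cap of height $q$ and its rescaled polar body by
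\begin{align*}
K(e,q)&=\{z\in K:z\cdot e\ge h_K(e)-q\},\\
S(e,q)&=\{y\in\R^N:|y|\le1,\ |(z-z')\cdot y|\le q\ \text{ for all }z,z'\in K(e,q)\}.
\end{align*}

\begin{lemma}\label{caps}
Let $b=22(N+1)$, and let $\nu$ be a Borel measure on $K$ with $\nu(K)\le|B_1|$. For every integer $J\ge1$ there are a unit vector $e$ and $q\in[b^{-2J},b^{-J}]$ such that
\[
\nu\big(K(e,14q)\big)\le C\,|S(e,q)|,
\]
where $C$ depends only on $N$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be a closed ball of radius $1/2$ centred at a unit vector. For $z\in K$, the function $\phi_z(k)=h_K(k)-z\cdot k$ is non-negative, convex, positively $1$-homogeneous and $2$-Lipschitz. For $t\in\,]0,1]$ and $k\in\mathcal D$ set
\[
\Sigma(z,t)=\{k'\in\mathcal D:\phi_z(k')\le t\},\qquad W_t(k)=\sup\{|\Sigma(z,t)|:z\in K,\ \phi_z(k)\le t\}.
\]
The function $W_t(k)$ is upper semicontinuous in $k$ and non-decreasing in $t$. Choosing $z$ with $\phi_z(k)=0$ shows that $c\,t^N\le W_t(k)\le|\mathcal D|$. Since $W_t\ge|\Sigma(z,t)|$ on $\Sigma(z,t)$, Fubini's theorem gives
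\[
\int_{\mathcal D}\frac{\nu(\{z:\phi_z(k)\le t\})}{W_t(k)}\,dk=\int_K\int_{\Sigma(z,t)}\frac{dk}{W_t(k)}\,d\nu(z)\le|B_1|.
\]
Let $t_j=b^{-j}$. The logarithms in the next sum telescope, so
\[
\sum_{j=J}^{2J-1}\int_{\mathcal D}\left(\frac{\nu(\{z:\phi_z(k)\le t_j\})}{W_{t_j}(k)}+\log\frac{W_{t_j}(k)}{W_{t_{j+1}}(k)}\right)dk\le C\,J.
\]
Both terms are non-negative, hence for some $j$ and $k$ both are at most $C$. With $q=t_{j+1}$, it follows that
\[
\nu(\{z:\phi_z(k)\le bq\})\le C\,W_q(k).
\]
Choose $z_0\in K$ such that the convex set $\Sigma=\Sigma(z_0,q)$ contains $k$ and $|\Sigma|\ge W_q(k)/2$. By John's theorem there are $k_0\in\Sigma$ and an ellipsoid $Y$ centred at the origin such that
\[
k_0+Y\subseteq\Sigma\subseteq k_0+NY.
\]
Set $e=k_0/|k_0|$. It suffices to prove that
\beq\label{incl}
K(e,14q)\subseteq\{z:\phi_z(k)\le bq\}\qquad\text{and}\qquad\tfrac1{44}\,Y\subseteq S(e,q).
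\eeq

Let $z\in K(e,14q)$. Since $|k_0|\le3/2$, we have $\phi_z(k_0)\le21q$. The linear function
\[
\lambda(y)=(z-z_0)\cdot y=\phi_{z_0}(y)-\phi_z(y)
\]
is at most $q$ on $\Sigma$, and $\lambda(k_0)\ge-21q$. Thus $\lambda\le22q$ on $Y$, and by symmetry $|\lambda|\le22q$ on $Y$. As $z$ is arbitrary and $Y\subseteq\overline{B_1(0)}$, this gives the second inclusion in \eqref{incl}. The first follows from
\[
\phi_z(k)=\phi_{z_0}(k)-\lambda(k_0)-\lambda(k-k_0)\le q+21q+22Nq=bq.\qedhere
\]
\end{proof}

\section{Proof of the main results}\label{S8}

\subsection{The homogeneous equation}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{reg} and Corollary \ref{Lip}, it remains to prove \eqref{hol} for regular solutions. Let $K_r$ be the closed convex hull of $Du(B_r)$. The functional
\[
{\sf w}(K)=\int_{\mathbb S^{N-1}}h_K\,d\mathcal H^{N-1}
\]
is monotone, translation invariant, homogeneous of degree one, and comparable to $\diam K$. By scaling and iteration, it is therefore enough to show that
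\beq\label{goal}
{\sf w}(K_{1/4})\le(1-c)\,{\sf w}(K_1)
\eeq
for regular solutions in a neighbourhood of $\overline{B_1}$. By \eqref{inv} we can assume that $K=K_1$ contains the origin and has diameter $1$.

Let $J$ be an integer to be chosen, and take $e$ and $q$ from Lemma \ref{caps}, applied to the measure $\nu(G)=|\{x\in B_1:Du(x)\in G\}|$. Set $S=S(e,q)$ and
\[
\omega=\frac q{\max\{q,\diam K(e,q)\}}.
\]
Then $\overline{B_\omega(0)}\subseteq S$. Also $S\subseteq\{|y\cdot\zeta|\le\omega\}$, where $\zeta$ is the direction of a diameter of $K(e,q)$, or any direction if $\omega=1$. Pick $p\in K$ with $p\cdot e=h_K(e)$, and consider the regular solution
\[
\tilde u(x)=\frac{p\cdot x-u(x)}q.
\]
Clearly $\partial_e\tilde u\ge0$. By convexity,
\[
p+\frac{Du-p}{1+\partial_e\tilde u}\in K(e,q)
\]
at each point of $B_1$, so $|D\tilde u\cdot y|\le1+\partial_e\tilde u$ for all $y\in S$. Hence $\tilde u$ is $(e,\omega)$-monotone and obeys \eqref{PS}. Let $T=T_\omega$. There are two cases.

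\smallskip
\emph{Case 1: $\tilde u(x+Te)-\tilde u(x)\ge T$ for all $x\in B_{1/2}$.} By Proposition \ref{PA}, $\partial_e\tilde u\ge1/2$ in $B_{1/4}$. Thus
\[
h_K(e)-h_{K_{1/4}}(e)\ge q/2\ge b^{-2J}/2.
\]

\emph{Case 2: $\tilde u(x_0+Te)-\tilde u(x_0)<T$ for some $x_0\in B_{1/2}$.} Proposition \ref{PB} and Lemma \ref{caps} give
\[
c\,\omega^{-\frac1{\kappa+1}}\,\big(\log(2/\omega)\big)^{-N}\,|S|\le\big|\{x\in B_1:\partial_e\tilde u\le14\}\big|=\nu\big(K(e,14q)\big)\le C\,|S|.
\]
Therefore $\omega\ge\omega_0(N,\delta)>0$. Then \eqref{chain} with $\tau=T$ gives $|D\tilde u|\le C_2$ in $B_{1/2}$, where $C_2=C_2(N,\delta)$ does not depend on $J$. We now fix $J=J(N,\delta)$ so that $C_2\,b^{-J}\le1/4$, and obtain
\[
\diam K_{1/4}\le2\,C_2\,q\le1/2.
\]
As $K$ has width $1$ in some direction, $h_K-h_{K_{1/4}}\ge1/4$ at some unit vector.

\smallskip
In both cases the non-negative, $2$-Lipschitz function $h_K-h_{K_{1/4}}$ is at least $b^{-2J}/2$ at a point of $\mathbb S^{N-1}$. Hence ${\sf w}(K)-{\sf w}(K_{1/4})\ge c$. Since ${\sf w}(K)\le C$, this proves \eqref{goal}.
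\end{proof}

\subsection{The equation with a right-hand side}
Let $u$, $V$ and $\mu$ be as in Theorem \ref{T2}. For a fixed centre, define the excess
\[
{\sf E}(r)=\min_{\xi\in\R^N}\fint_{B_r}|V-\xi|\,dx.
\]

\begin{lemma}\label{excess}
There is $\tau=\tau(N,\delta)\in\,]0,1/4]$ such that, whenever $B_r\Subset\Omega$,
\beq\label{rec}
{\sf E}(\tau r)\le\tfrac12\,{\sf E}(r)+C\,r^{1-N}|\mu|(B_r).
\eeq
\end{lemma}

\begin{proof}
It suffices to find $\tau$ and $\eps\in\,]0,1]$ with the following property: for $\sigma>0$, the conditions ${\sf E}(r)\le\sigma$ and $r^{1-N}|\mu|(B_r)\le\eps\sigma$ imply ${\sf E}(\tau r)\le\sigma/2$. Rescale, and use \eqref{inv} with $\A(z)$ equal to an optimal $\xi$ and $a_z(\rho)=\sigma$. We are reduced to
\[
r=\sigma=1,\qquad\A(0)=0,\qquad a_0(1)=1,\qquad\fint_{B_1}|V|\,dx\le1,\qquad|\mu|(B_1)\le\eps.
\]
Write $a=a_0$, $N'=N/(N-1)$ and $B=B_{3/4}$. All level sets below are taken within $B$, and we assume that $0$ is a median of $u$ in $B$. Let ${\sf T}_k$ be the truncation at the levels $\pm k$. We will use the inequality $s\le t+\Phi(s)/a(t)$, valid for all $s,t>0$.

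\smallskip
\emph{Step 1: tails of $u$ and $Du$.} Apply \eqref{test} to $\eta\,{\sf T}_k(u)$, where $\eta$ is a cut-off function in $B_1$ equal to $1$ on $B$. We get
\beq\label{tr}
\int_{\{|u|<k\}}\Phi(|Du|)\,dx\le C\,k\qquad\forall\,k>0.
\eeq
Let $m(k)=|\{|u|>k\}|$. The function ${\sf T}_{2k}(u)-{\sf T}_k(u)$ has median $0$, so the Sobolev--Poincar\'e inequality gives, for all $t>0$,
\[
k\,m(2k)^{1/N'}\le C\int_{\{k<|u|<2k\}}|Du|\,dx\le C\left(t\,m(k)+\frac k{a(t)}\right).
\]
Fix $\gamma=\gamma(N,\delta)\in\,]0,1/(2\kappa)]$ such that $(2\kappa N'+1)\,\gamma\le(N'-1)/\kappa$. Take $k\ge1$ and $t=k^{1-\gamma}$. Since $a$ is doubling, the function $M(k)=m(k)\,a(k^{1-\gamma})^{N'}$ satisfies
\[
M(2k)\le C\,k^{-\gamma}M(k)+C.
\]
Hence $M\le C$ on $[1,\infty[$. As $a(t)\ge c\,t^{1/\kappa}$ for $t\ge1$, we have in particular $m(k)\le Ck^{-\gamma}$.

For $t\ge1$, \eqref{A2} gives $a(t^{(1-\gamma)^2})\ge c\,t^{-2\kappa\gamma}a(t)$. So, by \eqref{tr} and the choice of $\gamma$,
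\beq\label{tail}
|\{|Du|>t\}|\le m(t^{1-\gamma})+\frac{C\,t^{1-\gamma}}{\Phi(t)}\le C\,\frac{t^{2\kappa\gamma N'}}{a(t)^{N'}}+C\,\frac{t^{-\gamma}}{a(t)}\le C\,\frac{t^{-\gamma}}{a(t)}.
\eeq
Summing over dyadic levels, we find
\beq\label{ui}
\int_{\{|Du|>t\}}|V|\,dx\le C\,t^{-\gamma}\qquad\forall\,t\ge1.
\eeq

\smallskip
\emph{Step 2: the comparison function.} Let $v\in u+W^{1,\Phi}_0(B)$ be the solution of \eqref{eq} given by Lemma \ref{reg}, and let $w=u-v$. Testing both equations with ${\sf T}_k(w)$ yields
\beq\label{comp}
\int_{\{|w|<k\}}\Phi_{Du}(|Dw|)\,dx\le C\,\eps\,k.
\eeq
Where $|Dw|\ge|Du|$, we have $\Phi(|Dw|)\le C\,\Phi_{Du}(|Dw|)$ by \eqref{A2}. Setting $G_k=\{|u|<2k,\ |w|<k\}$, we deduce from \eqref{tr} and \eqref{comp} that
\[
\int_{G_k}\Phi(|Dw|)\,dx\le C\,k.
\]
For $k\ge1$, the function $\tilde w={\sf T}_k(w)\min\{1,(2-|u|/k)_+\}$ belongs to $W^{1,1}_0(B)$, and
\[
\int_B|D\tilde w|\,dx\le\int_{G_k}|Dw|\,dx+\int_{\{|u|<2k\}}|Du|\,dx\le C\left(\sqrt k+\frac k{a(\sqrt k)}\right)\le C\,k^{1-\gamma}.
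\]
Since $|\tilde w|=k$ on $\{|w|\ge k,\ |u|\le k\}$, Poincar\'e's inequality gives
\[
|\{|w|\ge k\}|\le m(k)+C\,k^{-\gamma}\le C\,k^{-\gamma}.
\]
Consequently
\[
|\{|Dw|>k\}|\le|B\setminus G_k|+\frac{C\,k}{\Phi(k)}\le C\,k^{-\gamma}.
\]
Together with \eqref{tail}, this shows that $\int_B|Dv|^{\gamma/2}\,dx\le C$. By \eqref{lip}, \eqref{hol} and \eqref{A2},
\beq\label{vreg}
\sup_{B_{1/4}}|Dv|\le C,\qquad\osc_{B_\tau}\A(Dv)\le C\,\tau^{\alpha/\kappa}\qquad\forall\,\tau\le1/4.
\eeq

\smallskip
\emph{Step 3: conclusion.} Let $0<\theta\le1\le k$. Where $|Du|\le k$ and $|Dw|>\theta$, \eqref{A2} gives $\Phi_{Du}(|Dw|)\ge c\,\theta\,(\theta/k)^\kappa$. So \eqref{comp} and the tail bounds on $Du$ and $w$ imply
\[
|\{|Dw|>\theta\}|\le C\,k^{-\gamma}+C_{k,\theta}\,\eps.
\]
Thus the measure of this set tends to $0$ as $\eps\to0$, at a rate depending only on $N$, $\delta$ and $\theta$. By \eqref{ui} and \eqref{vreg}, the same is true of the integral of $|V|+|\A(Dv)|$ over its intersection with $B_{1/4}$. In the rest of $B_{1/4}$ we have $|V-\A(Dv)|\le C\,\theta^{1/\kappa}$. Hence
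\[
\int_{B_{1/4}}|V-\A(Dv)|\,dx\le\varpi(\eps),
\]
where $\varpi$ depends only on $N$ and $\delta$, and $\varpi(\eps)\to0$ as $\eps\to0$. It follows that
\[
{\sf E}(\tau)\le C\,\tau^{\alpha/\kappa}+C\,\tau^{-N}\varpi(\eps).
\]
Choosing first $\tau$ and then $\eps$ makes the right-hand side at most $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
All balls are centred at $x$. Let $r_j=\tau^jR/2$. The intervals $]r_j,2r_j[$ are disjoint, so $\sum_jr_j^{1-N}|\mu|(B_{r_j})\le C\,{\bf I}^\mu(x,R)$. Summing \eqref{rec} gives
\[
\sum_{j\ge0}{\sf E}(r_j)\le C\,{\sf E}(R)+C\,{\bf I}^\mu(x,R).
\]
The means of $V$ on $B_{r_j}$ and on $B_{r_{j+1}}$ differ by at most $C\,{\sf E}(r_j)$, hence they converge. Since ${\sf E}(r_j)\to0$, the point $x$ is a Lebesgue point of $V$, and
\beq\label{fin}
\left|V(x)-\fint_{B_R}V\,dy\right|\le C\,{\sf E}(R)+C\,{\bf I}^\mu(x,R).
\eeq
This implies \eqref{pot}.

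Suppose that $\mu\in L^{N,1}_{\rm loc}(\Omega)$. Let $\mu^{**}(t)$ be the mean on $[0,t]$ of the decreasing rearrangement of $\mu$, restricted to a compact subset of $\Omega$ containing the balls considered. Then
\[
{\bf I}^\mu(x,R)\le C\int_0^{|B_R|}t^{1/N}\,\mu^{**}(t)\,\frac{dt}t,
\]
which tends to $0$ as $R\to0$, locally uniformly in $x$. By \eqref{rec} the same holds for ${\sf E}(R)$. Then \eqref{fin} shows that $V$ is a locally uniform limit of continuous functions. Hence $Du=\A^{-1}(V)$ is continuous.

Finally, if $\mu\in L^q_{\rm loc}(\Omega)$ with $q>N$, the last term in \eqref{rec} is $O(r^{1-N/q})$. So ${\sf E}(r)=O(r^{\beta'})$ locally uniformly, for some $\beta'=\beta'(N,\delta,q)>0$. By Campanato's theorem $V\in C^{0,\beta'}_{\rm loc}(\Omega)$. Since $\A^{-1}$ is locally $1/\kappa$-H\"older continuous by \eqref{A1} and \eqref{A2}, we conclude that $Du\in C^{0,\beta'/\kappa}_{\rm loc}(\Omega)$.
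\end{proof}

\end{document}
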